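\documentclass[11pt]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage[a4paper, centering]{geometry}
\usepackage[final]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\BB{\mathbb{B}}
\def\Sph{\mathbb{S}}
\def\eps{\varepsilon}
\def\pscal#1#2{\left\langle#1,\,#2\right\rangle}

\begin{document}

\title[Nonconvex Chebyshev sets]{On the existence of nonconvex Chebyshev sets \\ in Hilbert spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We construct a bounded open convex subset of $\ell^2$ whose boundary contains exactly one nearest point to every point of the space. Hence every infinite-dimensional Hilbert space contains a nonconvex Chebyshev set, which settles the problem of Klee, Efimov and Stechkin. The boundary is a $C^{1,1}$ hypersurface, as close as we wish to the unit sphere. As a consequence, the farthest point problem also has a negative answer. The construction gives nonconvex Chebyshev sets in all infinite-dimensional Banach spaces which are uniformly convex and uniformly smooth.
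\end{abstract}

\maketitle

\section{Introduction}\label{intro}

A nonempty subset $S$ of a normed space is called a {\it Chebyshev set} if every point of the space has exactly one nearest point in $S$.

By a theorem of Bunt \cite{Bunt} and Motzkin \cite{Mot}, the Chebyshev sets of $\R^n$ are the nonempty closed convex sets. If a unique nearest point is required only in a tube around $S$, one gets Federer's sets with positive reach \cite{Fed}. Crasta and Fragal\`a \cite{CF} proved that a connected planar set with positive reach and empty interior is a point or a $C^{1,1}$ curve, and deduced which planar domains have their cut locus equal to their high ridge. Further structure theorems are due to Rataj and Zaj\'{\i}\v{c}ek \cite{RZ1,RZ2} and to Lytchak \cite{Ly}.

This theory rests on the fact that, in $\R^n$, a single-valued projection is continuous, so that uniqueness of nearest points and smoothness of the distance function amount to the same thing. In Hilbert spaces, the theory of proximally smooth sets \cite{CSW,PRT} takes the smoothness of the distance as its starting point. Whether uniqueness alone has the same geometric force is an old problem, whose basic form is the following:

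\medskip
\centerline{\it (*) Is every Chebyshev set in a Hilbert space convex?}

\medskip
The question goes back at least to the papers of Klee \cite{Kl1} and of Efimov and Stechkin \cite{ES} from 1961, and to the best of our knowledge it has remained open; see the surveys \cite{AT,BV,Bor,FM} and the problem list \cite{HU}. The answer is positive if the set is weakly closed \cite{Kl1} or approximatively compact \cite{ES}, if the projection is continuous \cite{Asp,Vla}, and even if the projection has countably many discontinuities (see \cite{BV,WF}). On the other hand, Klee \cite{Kl2} suspected a negative answer, and Asplund \cite{Asp} showed that, if there is a counterexample, then there is one whose complement is bounded and convex. Johnson \cite{Joh} found a nonconvex Chebyshev set in the incomplete inner product space of finitely supported sequences (see also \cite{Jia,BV}).

\smallskip
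We prove that the answer to (*) is negative in every Hilbert space of infinite dimension. In $\ell^2$, the unit sphere can be turned into a Chebyshev set by an arbitrarily small perturbation, which is still a convex hypersurface of class $C^{1,1}$ (see Theorem \ref{t:main}). The same method works in a class of Banach spaces which includes $\ell^p$ and $L^p(0,1)$ for $1<p<\infty$ (see Theorem \ref{t:banach}). It also shows that a Chebyshev set in $\ell^2$ need not be proximally smooth of any radius (see Theorem \ref{t:reach}).

\smallskip
This allows us to answer a companion question, which also originates in \cite{Kl1} and is known as the farthest point problem:

\medskip
\centerline{\it (**) If every point has exactly one farthest point in $A$, must $A$ be a singleton?}

\medskip
The answer is again negative, and there is a counterexample which is a convex body in $\ell^2$ (see Theorem \ref{t:far}).

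\smallskip
Let us describe the construction. As suggested by the work of Klee and Asplund, we look for a union of half-spaces. This leads us to seek a convex function $G$ on the closed unit ball such that, for every $x$, the set of minimizers of $G-\pscal{x}{\cdot}$ contains exactly one unit vector. We obtain $G$ by alternating two operations. The first one modifies a convex function outside a closed convex set $K$, in such a way that the rest of the ball becomes foliated by oriented chords on which the function is affine. Here the dimension is used: the closer a chord is to $K$, the later are the coordinates which carry its direction. The second operation enlarges $K$ so that it contains the final endpoint of each of these chords, but not the initial one. The next modification then cuts off the initial endpoints. We can make the sets $K$ exhaust the open ball, so that each interior point is settled after finitely many steps. For this reason the completeness of the space causes no difficulty.

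\smallskip
The paper is organized as follows. After fixing the notation, we state the results in Section \ref{main}. In Section \ref{secback} we recall some standard facts and reduce the problem to the construction of $G$, which is carried out in Section \ref{seccontact}. The proofs are completed in Section \ref{secproofs}.

\bigskip
{\sc Notation.}
All spaces are real, and $\N=\{1,2,\dots\}$. The norms of a Banach space $X$ and of its dual $X^*$ are denoted by $|\cdot|$, and the pairing by $\pscal{\cdot}{\cdot}$. A Hilbert space is identified with its dual. We write $B_r$ for the open ball of $X$ with center $0$ and radius $r$, and $[p,q]$ for the segment joining $p$ and $q$. For a nonempty set $S\subset X$ we put
\[
d_S(x):=\inf_{c\in S}|x-c|\,,\qquad \pi_S(x):=\{c\in S\ :\ |x-c|=d_S(x)\}\,,
\]
and we treat $\pi_S$ as a map when it is single-valued. Finally, $a^+:=\max\{a,0\}$, and $\partial G$ is the subdifferential of a convex function $G$.

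\section{Main results}\label{main}

The second part of the next definition is the one used in \cite{CF} for subsets of $\R^n$.

\begin{definition}\label{d:cheb}
Let $S$ be a nonempty closed subset of a Banach space $X$. It is a {\it Chebyshev set} if $\pi_S(x)$ is a singleton for all $x\in X$. It is {\it proximally $C^1$ of radius $r>0$} if $d_S$ is continuously Fr\'echet differentiable on $\{0<d_S<r\}$.
\end{definition}

\begin{theorem}\label{t:main}
For every $\eps\in(0,1/8)$ there is an open convex set $\Omega\subset\ell^2$, with
\[
B_1\subseteq\Omega\subseteq B_{1+\eps}\,,
\]
which has the following properties:
\begin{itemize}
\item[(i)] both $\ell^2\setminus\Omega$ and $S:=\partial\Omega$ are Chebyshev sets;
\item[(ii)] $\pi_S$ is locally Lipschitz outside the compact set
\[
Z:=\{x\in\ell^2\ :\ |x_n|\le\eps\,2^{-n}\ \text{ for all } n\in\N\}\,;
\]
\item[(iii)] $S$ is a hypersurface of class $C^{1,1}$, and it is proximally $C^1$ of radius $1-\eps$.
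\end{itemize}
\end{theorem}

Neither of the two sets in (i) is convex, since each of them meets every ray from the origin and does not contain the origin.

\begin{corollary}\label{c:hilbert}
All Chebyshev sets of a Hilbert space $H$ are convex if and only if $H$ has finite dimension. The same is true for bounded Chebyshev sets.
\end{corollary}

The scalar product is not needed for the existence part.

\begin{theorem}\label{t:banach}
Let $X$ be an infinite-dimensional, reflexive, strictly convex Banach space, whose norm is Fr\'echet differentiable away from the origin. Then there is an open convex set $\Omega\subset X$ such that $X\setminus\Omega$ and $\partial\Omega$ are nonconvex Chebyshev sets. If $X$ is separable and $\eps\in(0,1)$, one can require that $B_1\subseteq\Omega\subseteq B_{1+\eps}$.
\end{theorem}

\begin{remark}\label{r:comments}
(i) Theorem \ref{t:banach} applies to every infinite-dimensional Banach space which is uniformly convex and uniformly smooth.

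\smallskip
(ii) For a bounded domain in $\R^n$, the set of points with more than one nearest boundary point contains the high ridge, where the distance from the boundary is maximal (see \cite[Section 2]{CF}), and it has the homotopy type of the domain \cite{Lie}. For the domain of Theorem \ref{t:main} this set is empty. In particular, a largest ball inscribed in $\Omega$ touches $\partial\Omega$ at exactly one point.

\smallskip
(iii) Some exceptional set is necessary in Theorem \ref{t:main} (ii). By the results quoted in the Introduction, it cannot be countable.
\end{remark}

In $\R^n$, a closed set is proximally $C^1$ of radius $r$ as soon as nearest points are unique in $\{d_S<r\}$. In $\ell^2$ this fails even if one is allowed to decrease the radius.

\begin{theorem}\label{t:reach}
There is a Chebyshev set in $\ell^2$ which is not proximally $C^1$ of any radius.
\end{theorem}

We come to question (**). A {\it farthest point} from $x$ in a bounded set $A$ is a point of $A$ at which $|\cdot-x|$ attains its supremum over $A$.

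\begin{theorem}\label{t:far}
There is a bounded closed convex set $A\subset\ell^2$, with nonempty interior, such that every $x\in\ell^2$ has exactly one farthest point in $A$. Consequently, question $(**)$ has a negative answer in every infinite-dimensional Hilbert space.
\end{theorem}

\section{Background material}\label{secback}

The construction uses only the following textbook facts. We refer to \cite{FHHMZ} for (i)--(iii) and to \cite{BC} for (iv).

\begin{proposition}\label{p:back}
\
\begin{itemize}
\item[(i)] In a reflexive Banach space, a nonempty bounded closed convex set is weakly compact, and every continuous convex function on it attains its minimum. If the space is also strictly convex, every nonempty closed convex set is a Chebyshev set.

\item[(ii)] {\rm (Markushevich)} If $Y$ is an infinite-dimensional separable Banach space, there are $e_n\in Y$ and $e_n^*\in Y^*$, $n\in\N$, such that $e_n^*(e_m)=\delta_{nm}$, $|e_n^*|=1$, and the functionals $e_n^*$ separate the points of $Y$.

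\item[(iii)] {\rm (\v{S}mulyan)} Let the norm of $X$ be Fr\'echet differentiable at a unit vector $u$, and let $c\in X^*$ satisfy $|c|=\pscal{u}{c}=1$. If $y_k\in X^*$, $|y_k|\le1$ and $\pscal{u}{y_k}\to1$, then $|y_k-c|\to0$.

\item[(iv)] Let $G$ be convex and Lipschitz on the ball $B_2$ of a Hilbert space. Then $\partial G$ is monotone and has nonempty values. A point $y\in\overline B_1$ minimizes $G-\pscal{x}{\cdot}$ over $\overline B_1$ if and only if
\[
x=p+\mu y\quad\text{with}\quad p\in\partial G(y),\quad \mu\ge0,\quad \mu(1-|y|)=0\,.
\]
Moreover, the unique minimizer of $G+\frac12|\cdot-a|^2$ over $\overline B_1$ depends continuously on $a$, and a point $y\in B_1$ is this minimizer if and only if $a-y\in\partial G(y)$.
\end{itemize}
\end{proposition}

From now on $Y$ is a reflexive Banach space, with closed unit ball $\BB$ and unit sphere $\Sph$.

\begin{definition}
Let $G\colon\BB\to\R$ be convex and continuous, and let $x$ be a continuous linear functional on $Y$. The {\it contact set} $F(x)$ is the set of minimizers of $G-\pscal{x}{\cdot}$ over $\BB$.
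\end{definition}

Each contact set is nonempty and convex, and $G$ is affine on it. The link with nearest points is the following.

\begin{lemma}\label{l:red}
Let $X$ be reflexive and strictly convex, and let $Y$ be a closed subspace of $X^*$. Let $G\colon\BB\to\R$ be convex and continuous, and assume that, for every $x\in X$, the contact set $F(x)$ contains exactly one point $w(x)$ of $\Sph$. Set
\begin{equation}\label{f:delta}
\delta(x):=1+\min_{y\in\BB}\big(G(y)-\pscal{x}{y}\big)\,,\qquad x\in X\,.
\end{equation}
Then $\delta$ is concave and $1$-Lipschitz and, for every $t\in\R$, the set $C_t:=\{\delta\le t\}$ is a Chebyshev set with $d_{C_t}=(\delta-t)^+$.
\end{lemma}

\begin{proof}
The function $\delta$ is a minimum of $1$-Lipschitz affine functions. Since the minimum in \eqref{f:delta} is attained on $\Sph$, the set $C_t$ is the union of the closed half-spaces
\[
H_w:=\{x\in X\ :\ \pscal{x}{w}\ge1+G(w)-t\}\,,\qquad w\in\Sph\,.
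\]
Let $x\notin C_t$. For every $w\in\Sph$ we have
\[
d_{H_w}(x)=1+G(w)-t-\pscal{x}{w}\ge\delta(x)-t\,,
\]
with equality if and only if $w=w(x)$. Hence $d_{C_t}(x)=\delta(x)-t$, and the nearest points to $x$ in $C_t$ are its nearest points in $H_{w(x)}$. By Proposition \ref{p:back} (i) there is exactly one of them.
\end{proof}

\section{Construction of the contact sets}\label{seccontact}

Throughout this section we assume:

\medskip
\begin{itemize}
\item[(H)] $Y$ is an infinite-dimensional separable reflexive Banach space. For every $c\in\Sph$ there is $\xi\in Y^*$, with $|\xi|=\xi(c)=1$, such that every sequence $(y_k)$ in $\BB$ with $\xi(y_k)\to1$ converges to $c$ in norm.
\end{itemize}

\medskip
Applying (H) to the midpoint of a segment, we see that $\Sph$ contains no nontrivial segment. The reader interested only in Hilbert spaces may take $Y=\ell^2$ with its standard basis, and $\xi=\pscal{c}{\cdot}$.

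We fix $e_n,e_n^*$ as in Proposition \ref{p:back} (ii), and we identify $y\in Y$ with the sequence of its coordinates $y_n:=e_n^*(y)$. Then $Y$ contains all finitely supported sequences, and
\[
\BB\subseteq[-1,1]^{\N}\subset Q:=[-2,2]^{\N}\,.
\]
For a bounded sequence $v$ we set
\[
\|v\|_1:=\sum_{n}2^{-n}|v_n|\,,\qquad \|v\|_2:=\Big(\sum_n4^{-n}v_n^2\Big)^{1/2}.
\]
Thus $\|v\|_2\le\|v\|_1$, and $\|y\|_1\le|y|$ for $y\in Y$. On $Q$ the norm $\|\cdot\|_1$ induces the product topology, for which $Q$ is compact. {\it Topological and Lipschitz properties on $Q$ always refer to $\|\cdot\|_1$, whereas closed subsets of $\BB$ are meant to be closed for the norm of $Y$.} A closed convex subset of $\BB$ is weakly compact, and therefore it is a compact subset of $Q$.

\begin{definition}\label{d:ruled}
Let $K\subseteq\BB$ be closed and convex, possibly empty. A convex function $G\colon Q\to\R$ is {\it ruled off $K$} if there is a map $v\colon\BB\setminus K\to Y\setminus\{0\}$, continuous for the norm of $Y$, such that for every $y\in\BB\setminus K$ the chord
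\[
I(y):=\BB\cap\big(y+\R\,v(y)\big)
\]
has the following properties:
\begin{itemize}
\item[(R1)] $I(y)\cap K=\emptyset$, the function $G$ is affine on $I(y)$, and $v(y')$ is a positive multiple of $v(y)$ for all $y'\in I(y)$;
\item[(R2)] if $y'\in\BB$ and $G$ is affine on $[y,y']$, then $y'\in I(y)$.
\end{itemize}
\end{definition}

Our first aim is to show that any convex Lipschitz function on $Q$ can be made ruled off $K$, without changing it to first order at the points of $K$. We need an auxiliary function.

\begin{lemma}\label{l:phi}
Let $K\subseteq Q$ be compact and convex, possibly empty, and let $\eta>0$. There is a convex $\eta$-Lipschitz function $\varphi\colon Q\to[0,\eta]$ which vanishes exactly on $K$, and which is not affine on any segment $[z,z']\subset Q$ with $z\notin K$ and $z'\ne z$.
\end{lemma}

\begin{proof}
Let $(\ell_i)$ be an enumeration of the affine functions of finitely many coordinates which have rational coefficients and are negative on $K$. Each function $(\ell_i^+)^2$ is convex, bounded and Lipschitz on $Q$. Hence, for small enough $a_i>0$, the function $\varphi:=\sum_ia_i(\ell_i^+)^2$ is convex, $\eta$-Lipschitz, bounded by $\eta$, and zero on $K$.

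Let $z\notin K$ and $z'\ne z$. By compactness there is $N$ such that the projection $P$ onto the first $N$ coordinates satisfies $Pz\notin P(K)$ and $Pz\ne Pz'$. We separate $Pz$ strictly from the compact convex set $P(K)$, and perturb the coefficients slightly. This gives an index $i$ with $\ell_i(z)>0$ and $\ell_i(z)\ne\ell_i(z')$. Then $\varphi(z)>0$, and $(\ell_i^+)^2$ is not affine on $[z,z']$. As all the summands are convex, $\varphi$ is not affine there either.
\end{proof}

\begin{proposition}\label{p:rule}
Let $G\colon Q\to\R$ be convex and $L$-Lipschitz, let $K\subseteq\BB$ be closed and convex, possibly empty, and let $\eta\in(0,1)$. There is a convex $(L+3\eta)$-Lipschitz function $\widetilde G\colon Q\to\R$ such that:
\begin{itemize}
\item[(i)] $0\le\widetilde G-G\le\eta$ on $Q$, and $\widetilde G=G$ exactly on $K$;
\item[(ii)] $\widetilde G(y')-G(y')\le\|y'-y\|_1^2$ for all $y\in K$ and $y'\in Q$;
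\item[(iii)] $\widetilde G$ is ruled off $K$.
\end{itemize}
\end{proposition}

\begin{proof}
We add to $G$ a penalization which is small, but is steep for $\|\cdot\|_1$ at every point of $\BB\setminus K$. Then we take the infimal convolution with a norm, that is, the classical Pasch--Hausdorff envelope (see \cite{BC}).

\medskip
\textsl{Step 1: the penalization.}
Let $\varphi$ be given by Lemma \ref{l:phi}. Fix $m\in\N$ with $2^m>2L+4$, put $n_j:=3j+m$ for $j\in\N$, and define on $Q$
\[
\psi_j(z):=2^{-j}\varphi(z)-4^{-j}\,(3-z_{n_j})\,,\qquad \psi:=\sup_{j\in\N}\psi_j\,.
\]
The functions $\psi_j$ are convex and continuous, and they tend to $0$ uniformly. So $\psi$ is convex, continuous and nonnegative. Since $1\le3-z_{n_j}\le5$, we have
\[
2^{-j}\big(\varphi-5\cdot2^{-j}\big)\le\psi_j\le2^{-j}\varphi-4^{-j}\le\varphi^2/4\,.
\]
It follows that $\psi$ vanishes exactly on $K$, that $\psi\le\eta$, and that
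\begin{equation}\label{f:quad}
\psi(y')\le\|y'-y\|_1^2\qquad\forall\,y\in K,\ y'\in Q\,.
\end{equation}

For $z\in Q\setminus K$ let $J(z):=\{j\,:\,\psi_j(z)=\psi(z)\}$. As $\psi(z)>0$ and $\psi_j\to0$ uniformly, the set $J(z)$ is finite and nonempty, and
\begin{equation}\label{f:loc}
J(z')\subseteq J(z)\quad\text{and}\quad\psi(z')=\max_{j\in J(z)}\psi_j(z')\qquad\text{for all $z'\in Q$ near $z$.}
\end{equation}
We also claim that
\begin{equation}\label{f:strict}
\text{$\psi$ is not affine on $[z,z']$ if $z\notin K$ and $z'\ne z$.}
\end{equation}
Assume the contrary. Choose a point $q\notin K$ in the relative interior of the segment, and $j\in J(q)$. On the segment, $\psi_j-\psi$ is convex and nonpositive, and it vanishes at $q$. Hence it vanishes identically. Then $\psi_j$, and so $\varphi$, is affine on $[z,z']$, against Lemma \ref{l:phi}.

\medskip
\textsl{Step 2: the function $\widetilde G$.}
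Consider the norm
\[
h(v):=(L+2\eta)\|v\|_1+\eta\|v\|_2\le(L+3\eta)\|v\|_1\,,
\]
and, for $y,z\in Q$, set
\[
E_y(z):=G(z)+\psi(z)+h(y-z)\,,\qquad\widetilde G(y):=\min_{z\in Q}E_y(z)\,.
\]
Since $E_y(z)$ is jointly convex in $(y,z)$, the function $\widetilde G$ is convex. By the triangle inequality,
\begin{equation}\label{f:lip}
|\widetilde G(y)-\widetilde G(y')|\le h(y-y')\,,
\end{equation}
so $\widetilde G$ is $(L+3\eta)$-Lipschitz. Moreover,
\[
E_y(y)=G(y)+\psi(y)\,,\qquad E_y(z)\ge G(y)+\psi(z)+2\eta\|y-z\|_1\,.
\]
Thus $G\le\widetilde G\le G+\psi$, and $E_y(z)=G(y)$ if and only if $z=y\in K$. In view of \eqref{f:quad}, this proves (i) and (ii). It also shows that, for $y\in K$, the only minimizer of $E_y$ is $y$.

Now let $y\in Q\setminus K$. No minimizer $z$ of $E_y$ belongs to $K$. Otherwise $v:=y-z\ne0$, and \eqref{f:quad} would give, for small $s>0$,
\[
E_y(z+sv)-E_y(z)\le sL\|v\|_1+s^2\|v\|_1^2-s\,h(v)<0\,.
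\]
If $z$ and $z'$ are two minimizers, the three convex summands of $E_y$ are affine on $[z,z']$, so $z=z'$ by \eqref{f:strict}.

Therefore $E_y$ has a unique minimizer $z(y)$ for every $y\in Q$, and
\begin{equation}\label{f:zK}
z(y)\in K\quad\Longleftrightarrow\quad y\in K\,.
\end{equation}
By uniqueness and by the compactness of $Q$, the map $z(\cdot)\colon Q\to Q$ is continuous. We shall prove (iii) with
\[
v(y):=y-z(y)\,,\qquad y\in\BB\setminus K\,.
\]

\medskip
\textsl{Step 3: $v$ takes values in $Y$ and is continuous for the norm of $Y$.}
Let $y\in\BB\setminus K$, $z:=z(y)$ and $v:=v(y)$. We claim that
\begin{equation}\label{f:supp}
v_n=0\qquad\text{unless $n=n_j$ for some $j\in J(z)$.}
\end{equation}
Let $n$ be any other index. For $s\in[0,1]$ the point $z+sv_ne_n$ lies in $Q$, at distance $\rho:=s\,2^{-n}|v_n|$ from $z$. When $z$ is replaced by this point, $G$ increases by at most $L\rho$, and $h(y-\cdot)$ decreases by at least $(L+2\eta)\rho$. Each $\psi_j$ with $j\in J(z)$ increases by at most $\eta\rho$, because the coordinate $n_j$ does not change. By \eqref{f:loc}, the same is true of $\psi$ if $s$ is small. Hence
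\[
E_y(z+sv_ne_n)\le E_y(z)-\eta\rho
\]
for small $s>0$, which forces $v_n=0$.

By \eqref{f:supp}, the sequence $v(y)$ is finitely supported, so it belongs to $Y$. Let $y^k\to y$ in the norm of $Y$, with $y^k\in\BB\setminus K$. Then $z(y^k)\to z$ in $Q$, so $v(y^k)\to v(y)$ coordinatewise. By \eqref{f:loc} and \eqref{f:supp}, for large $k$ all the vectors $v(y^k)$ lie in the finite-dimensional space spanned by $e_{n_j}$, $j\in J(z)$. Hence they converge to $v(y)$ in norm.

\medskip
\textsl{Step 4: $v$ does not vanish.}
Let $y\in\BB\setminus K$, and set
\[
u:=\sum_{j\in J(y)}4^je_{n_j}\,,\qquad\text{so that}\qquad\|u\|_1\le\sum_{j\in\N}4^j\,2^{-3j-m}=2^{-m}.
\]
Since $y\in[-1,1]^\N$ and $u$ is finitely supported, $y-su\in Q$ for small $s>0$. For every $j\in J(y)$ we have
\[
\psi_j(y-su)\le\psi(y)-s+s\eta\|u\|_1\,,
\]
and by \eqref{f:loc} the same bound holds for $\psi(y-su)$ if $s$ is small. Adding the contributions of $G$ and $h$, we get
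\[
E_y(y-su)-E_y(y)\le-s+s\,(2L+4\eta)\,2^{-m}<0\,.
\]
Thus $z(y)\ne y$.

\medskip
\textsl{Step 5: proof of {\rm (R1)}.}
Let $y\in\BB\setminus K$, $z:=z(y)$ and $v:=v(y)$. We claim that
\begin{equation}\label{f:ray}
\widetilde G(z+tv)=G(z)+\psi(z)+t\,h(v)\qquad\text{whenever $t\ge0$ and $z+tv\in Q$.}
\end{equation}
The right-hand side is $E_{z+tv}(z)$. So the inequality $\le$ holds, with equality for $t=1$. For $t\in[0,1]$ the opposite inequality follows from \eqref{f:lip}, which gives $\widetilde G(z+tv)\ge\widetilde G(y)-(1-t)h(v)$. For $t>1$ it follows from the convexity of $\widetilde G$ and the equalities at $t=0$ and $t=1$.

By \eqref{f:ray} and the uniqueness of minimizers, the map $z(\cdot)$ takes the value $z$ at all these points $z+tv$. Since $z\notin K$, none of them lies in $K$, by \eqref{f:zK}. For $t=0$ we see that $z$ is a fixed point of $z(\cdot)$ outside $K$, so Step 4 implies that $z\notin\BB$. Thus the segment $I(y)$ contains $z+v$ but not $z$, and it consists of points $z+tv$ with $t>0$. At such a point the field equals $tv$. Together with \eqref{f:ray}, this proves (R1).

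\medskip
\textsl{Step 6: proof of {\rm (R2)}.}
Keep the notation of Step 5, and let $\widetilde G$ be affine on $[y,y']$, with $y'\in\BB$. Put $z':=z(y')$ and $v':=y'-z'$. By convexity,
\[
\widetilde G\Big(\frac{y+y'}2\Big)\le(G+\psi)\Big(\frac{z+z'}2\Big)+h\Big(\frac{v+v'}2\Big)\le\frac{\widetilde G(y)+\widetilde G(y')}2\,.
\]
The two ends are equal, so equality holds in the convexity inequality for each of $G$, $\psi$, $\|\cdot\|_1$ and $\|\cdot\|_2$. Hence $\psi$ is affine on $[z,z']$, and $z'=z$ by \eqref{f:strict}. Moreover $\|v+v'\|_2=\|v\|_2+\|v'\|_2$. Since $\|\cdot\|_2$ comes from a scalar product and $v\ne0$, we get $v'=tv$ for some $t\ge0$. Therefore $y'=z+tv\in I(y)$.
\end{proof}

The second operation selects one endpoint of each chord. Notice that, if $|y|<1$, then $y$ is in the relative interior of $I(y)$, and $I(y)$ meets $\Sph$ exactly at its two endpoints.

\begin{lemma}\label{l:select}
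Let $G$ be ruled off $K$, and let $r\in(0,1)$. There is a closed convex set $K'$, with $K\cup r\BB\subseteq K'\subseteq\BB$, which contains exactly one endpoint of $I(y)$ for every $y\in\BB\setminus K$ with $|y|<1$.
\end{lemma}

\begin{proof}
Consider the set of points where the field $v$ enters the ball:
\[
U:=\{c\in\Sph\setminus K\ :\ |c+t\,v(c)|<1\ \text{ for some } t>0\}\,.
\]
Since $K$ is closed and $v$ is continuous, $U$ is relatively open in $\Sph$. Hence
\[
D:=K\cup r\BB\cup(\Sph\setminus U)
\]
is a closed subset of $\BB$, disjoint from $U$. Let $K'$ be its closed convex hull.

Let $c\in U$, and let $\xi$ be given by (H). As $D$ is closed and $c\notin D$, we have $\sup_D\xi<1$. So $\sup_{K'}\xi<1$, and $c\notin K'$. This shows that $K'\cap\Sph=\Sph\setminus U$.

Now let $y\in\BB\setminus K$ with $|y|<1$, and let $c_\pm=y+t_\pm v(y)$, with $t_-<0<t_+$, be the endpoints of $I(y)$. By (R1), they are not in $K$, and $v(c_\pm)$ are positive multiples of $v(y)$. The ray from $c_-$ in this direction passes through $y$, while the ray from $c_+$ meets $\BB$ only at $c_+$. Thus $c_-\in U$ and $c_+\notin U$.
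\end{proof}

We can now construct the function required by Lemma \ref{l:red}.

\begin{proposition}\label{p:key}
For every $\eps\in(0,1)$ there is a convex $\eps$-Lipschitz function $G\colon Q\to[0,\eps]$ such that every contact set of $G|_{\BB}$ contains exactly one point of $\Sph$.

Moreover, for every $y\in Y$ with $|y|<1$ there is a segment $\sigma(y)$ such that every contact set containing $y$ is equal to $\sigma(y)$.
\end{proposition}

\begin{proof}
Set $G_0:=0$ and $K_0:=\emptyset$. Given $G_k$ and $K_k$, we apply Proposition \ref{p:rule} with $\eta_k:=\eps\,2^{-k-3}$, and obtain a function $G_{k+1}$ which is ruled off $K_k$. We denote its chords by $I_{k+1}(y)$. Then we apply Lemma \ref{l:select} to $G_{k+1}$ and $K_k$, with $r=1-2^{-k-1}$, and we call $K_{k+1}$ the resulting set.

Since $\sum_{k\ge0}3\eta_k\le\eps$, the functions $G_k$ increase uniformly to a convex $\eps$-Lipschitz function $G\colon Q\to[0,\eps]$. The sets $K_k$ increase, so Proposition \ref{p:rule} (i) gives
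\begin{equation}\label{f:eq}
G\ge G_k\,,\qquad\text{with equality exactly on }K_k\,.
\end{equation}

Let $x\in Y^*$. If $F(x)\subseteq\Sph$, then $F(x)$ is a singleton, because it is nonempty and convex and $\Sph$ contains no nontrivial segment.

Assume instead that $F(x)$ contains a point $y$ with $|y|<1$. Since $K_0=\emptyset$ and $K_l\supseteq(1-2^{-l})\BB$ for $l\ge1$, there is a unique $k\ge0$ with $y\in K_{k+1}\setminus K_k$. We shall prove that
\begin{equation}\label{f:face}
F(x)=I_{k+1}(y)\cap K_{k+1}=:\sigma(y)\,.
\end{equation}
This segment depends only on $y$ and, by the choice of $K_{k+1}$, it contains exactly one point of $\Sph$. So \eqref{f:face} implies both assertions.

Choose $l>k+1$ with $|y|<1-2^{-l}$. By \eqref{f:eq}, $G=G_l$ in a neighborhood of $y$ in $Y$. As $y\in K_j$ for $j=k+1,\dots,l-1$, Proposition \ref{p:rule} (ii) gives
\[
0\le G(y')-G_{k+1}(y')\le l\,|y'-y|^2
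\]
in this neighborhood. Put $f:=G_{k+1}-\pscal{x}{\cdot}$, and let $q\in\BB$. Using the convexity of $f$, the last estimate and the fact that $y\in F(x)$, we find for small $s>0$
\[
s\,\big(f(q)-f(y)\big)\ge f\big(y+s(q-y)\big)-f(y)\ge-l\,s^2|q-y|^2\,.
\]
Dividing by $s$ and letting $s\to0$, we see that $y$ minimizes $f$ over $\BB$.

If $y'$ is another minimizer of $f$, then $G_{k+1}$ is affine on $[y,y']$, so $y'\in I_{k+1}(y)$ by (R2). Conversely, by (R1), $f$ is affine on $I_{k+1}(y)$. It has a minimum at the relative interior point $y$, so it is constant there. Hence the set of minimizers of $f$ over $\BB$ is $I_{k+1}(y)$.

Finally, $G-\pscal{x}{\cdot}\ge f$, and the two functions have the same minimum over $\BB$, attained at $y$. So $F(x)$ consists of the minimizers of $f$ at which $G=G_{k+1}$. By \eqref{f:eq}, this is \eqref{f:face}.
\end{proof}

\section{Proofs of the results in Section \ref{main}}\label{secproofs}

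{\bf Proof of Theorem \ref{t:banach}}.
Let $Y$ be an infinite-dimensional separable closed subspace of $X^*$. If $X$ is separable, then so is $X^*$ by reflexivity, and we take $Y=X^*$. The space $Y$ is reflexive. Every $c\in\Sph$ attains its norm at a unit vector $u\in X$, and by Proposition \ref{p:back} (iii) the functional $\xi=\pscal{u}{\cdot}$ is as required in (H).

Fix $\eps\in(0,1)$, and let $G$ be given by Proposition \ref{p:key}. It is continuous on $\BB$, because $\|\cdot\|_1\le|\cdot|$. Define $\delta$ by \eqref{f:delta}, and let
\[
\Omega:=\{x\in X\ :\ \delta(x)>0\}\,.
\]
By Lemma \ref{l:red}, $\Omega$ is open and convex, and $X\setminus\Omega=C_0$ is a Chebyshev set. Since $0\le G\le\eps$, we have
\[
1-|x|\le\delta(x)\le1+\eps-\max_{y\in\BB}\pscal{x}{y}\,.
\]
Hence $B_1\subseteq\Omega$, and $\Omega\subseteq B_{1+\eps}$ if $Y=X^*$. In any case, if $u$ is as above, then $\pm2u\notin\Omega$. So neither $X\setminus\Omega$ nor $\partial\Omega$ is convex.

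For $x\in\Omega$, the nearest points in $\partial\Omega$ are the same as the nearest points in $X\setminus\Omega$. For $x\notin\Omega$, they are the same as the nearest points in the closed convex set $\overline\Omega$. In both cases there is exactly one, so $\partial\Omega$ is a Chebyshev set. \qed

\bigskip
{\bf Proof of Theorem \ref{t:main}}.
We follow the previous proof, with $X=Y=\ell^2$ and the standard basis. This gives $\Omega$ and statement (i). Since $\delta$ is concave and $\delta(0)>0$, we have $S=\{\delta=0\}$.

The function $G$ is convex and Lipschitz on $B_2\subset Q$. For $y\in\BB$ and $|s|<1$ it satisfies $|G(y+se_n)-G(y)|\le\eps\,2^{-n}|s|$, so that $\partial G(y)\subseteq Z\subset B_\eps$. By Proposition \ref{p:back} (iv), every $x\in\ell^2$ can be written as
\[
x=p+\mu\,w\,,\qquad w=w(x),\quad p\in\partial G(w),\quad\mu=|x-p|\ge d_Z(x)\,.
\]
If $x'=p'+\mu'w'$ is another point, the monotonicity of $\partial G$ gives
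\[
\pscal{x-x'}{w-w'}\ge\pscal{\mu w-\mu'w'}{w-w'}=\frac{\mu+\mu'}2\,|w-w'|^2\,.
\]
Hence
\begin{equation}\label{f:wlip}
|w(x)-w(x')|\le\frac{2\,|x-x'|}{d_Z(x)+d_Z(x')}\qquad\text{if }x\notin Z\,.
\end{equation}
From the definition of $\delta$ we also have
\[
-\pscal{x'-x}{w(x')}\le\delta(x')-\delta(x)\le-\pscal{x'-x}{w(x)}\,.
\]
So $\delta$ is Fr\'echet differentiable outside $Z$, and its gradient $-w$ is a locally Lipschitz unit vector field. Since $S\cap B_1=\emptyset$, the bound \eqref{f:wlip} is uniform near $S$, and the level set $S$ is a hypersurface of class $C^{1,1}$.

Next, let $\bar x:=x+\delta(x)w=p+(\mu+\delta(x))w$. We have
\[
\mu+\delta(x)=1+G(w)-\pscal{p}{w}\ge1-\eps>0\,.
\]
By Proposition \ref{p:back} (iv), $w\in F(\bar x)$, and so $\delta(\bar x)=1+G(w)-\pscal{\bar x}{w}=0$. Thus $\bar x\in S$. As $\delta$ is $1$-Lipschitz, we conclude that
\[
d_S(x)=|\delta(x)|\,,\qquad\pi_S(x)=x+\delta(x)\,w(x)\qquad\forall\,x\in\ell^2\,.
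\]
Now (ii) follows from \eqref{f:wlip}. The set $\{d_S<1-\eps\}$ does not meet $Z$, and this completes the proof of (iii). \qed

\bigskip
{\bf Proof of Corollary \ref{c:hilbert}}.
In finite dimension, this is the theorem of Bunt and Motzkin (see \cite{FM} for a proof). Otherwise $H$ has a closed subspace isometric to $\ell^2$. Let $P$ be the orthogonal projection onto it, and place in it the bounded set $S$ of Theorem \ref{t:main}. Since
\begin{equation}\label{f:pyth}
|x-c|^2=|x-Px|^2+|Px-c|^2\qquad\forall\,x\in H,\ c\in P(H)\,,
\end{equation}
$S$ is a Chebyshev set in $H$. \qed

\bigskip
{\bf Proof of Theorem \ref{t:reach}}.
We keep $G$ and $\delta$ from the proof of Theorem \ref{t:main}. For $a\in B_{1/2}$, let $y(a)$ be the minimizer of $G+\frac12|\cdot-a|^2$ over $\BB$, and let $x(a):=a-y(a)$. Comparison with the point $a$ gives $|y(a)-a|\le2\eps$, so $|y(a)|<1$. By Proposition \ref{p:back} (iv), the map $x(\cdot)$ is continuous and $y(a)\in F(x(a))$. Thus $-y(a)$ and $-w(x(a))$ are two distinct supergradients of $\delta$ at $x(a)$, and $\delta$ is not differentiable at $x(a)$.

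We claim that $a\mapsto\delta(x(a))$ is not constant. Every $y\in B_{1/4}$ is of the form $y(a)$: it suffices to take $a=y+p$ with $p\in\partial G(y)$. When $y(a)=0$, we have $\delta(x(a))=1+G(0)$. If this equality held for every $a$, then every $F(x(a))$ would contain $0$, and would be equal to $\sigma(0)$. So $B_{1/4}$ would be contained in a segment, which is absurd.

Therefore the values $\delta(x(a))$ fill some interval $(t,t')$ with $t<t'$. By Lemma \ref{l:red}, $C_t$ is a Chebyshev set, and its distance function $(\delta-t)^+$ fails to be differentiable at points whose distance from $C_t$ is positive and arbitrarily small. \qed

\bigskip
{\bf Proof of Theorem \ref{t:far}}.
We use Ficken's inversion argument, as in \cite{Kl1,Asp}. Let $S$ be given by Theorem \ref{t:main}, and let
\[
S^*:=\big\{c/|c|^2\ :\ c\in S\big\}\,.
\]
This set is closed and bounded, and it meets every ray from the origin at a distance at least $1/(1+\eps)$. So its closed convex hull $A$ is bounded and has nonempty interior.

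Fix $x\in\ell^2$, and set $r:=\sup_{b\in S^*}|b-x|=\sup_{a\in A}|a-x|$. Considering a point of $S^*$ on the ray opposite to $x$ (on any ray if $x=0$), we see that $\kappa:=r^2-|x|^2>0$. Expanding the squares, one checks that
\[
r^2-\Big|\frac{c}{|c|^2}-x\Big|^2=\frac{\kappa}{|c|^2}\left(\Big|c+\frac x\kappa\Big|^2-\frac{r^2}{\kappa^2}\right)\qquad\forall\,c\in S\,.
\]
The left-hand side is nonnegative and has infimum $0$, and $1\le|c|\le1+\eps$. Hence $d_S(-x/\kappa)=r/\kappa$. Moreover, $c/|c|^2$ is a farthest point from $x$ in $S^*$ if and only if $c\in\pi_S(-x/\kappa)$. So $x$ has exactly one farthest point in $S^*$.

It remains to show that every $a\in A$ with $|a-x|=r$ belongs to $S^*$. Since $a$ is in the closed convex hull of $S^*$, we have $\sup_{b\in S^*}\pscal{b-x}{a-x}\ge r^2$. On the other hand,
\[
|b-a|^2\le2r^2-2\pscal{b-x}{a-x}\qquad\forall\,b\in S^*\,.
\]
Thus $a$ lies in the closure of $S^*$, which is $S^*$. The last assertion of the theorem follows from \eqref{f:pyth}. \qed

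\begin{thebibliography}{99}

\bibitem{AT} A.R.~Alimov and I.G.~Tsar'kov, \emph{Geometric Approximation Theory}, Springer, Cham, 2021.

\bibitem{Asp} E.~Asplund, \emph{\v{C}eby\v{s}ev sets in Hilbert space}, Trans. Amer. Math. Soc. \textbf{144} (1969), 235--240.

\bibitem{BV} V.S.~Balaganskii and L.P.~Vlasov, \emph{The problem of convexity of Chebyshev sets}, Russian Math. Surveys \textbf{51} (1996), 1127--1190.

\bibitem{BC} H.H.~Bauschke and P.L.~Combettes, \emph{Convex Analysis and Monotone Operator Theory in Hilbert Spaces}, 2nd ed., Springer, Cham, 2017.

\bibitem{Bor} J.M.~Borwein, \emph{Proximality and Chebyshev sets}, Optim. Lett. \textbf{1} (2007), 21--32.

\bibitem{Bunt} L.N.H.~Bunt, \emph{Bijdrage tot de theorie der convexe puntverzamelingen}, Thesis, University of Groningen, 1934.

\bibitem{CSW} F.H.~Clarke, R.J.~Stern, and P.R.~Wolenski, \emph{Proximal smoothness and the lower-$C^2$ property}, J. Convex Anal. \textbf{2} (1995), 117--144.

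\bibitem{CF} G.~Crasta and I.~Fragal\`a, \emph{On the characterization of some classes of proximally smooth sets}, arXiv:1305.2810.

\bibitem{ES} N.V.~Efimov and S.B.~Stechkin, \emph{Approximative compactness and Chebyshev sets}, Dokl. Akad. Nauk SSSR \textbf{140} (1961), 522--524.

\bibitem{FHHMZ} M.~Fabian, P.~Habala, P.~H\'ajek, V.~Montesinos, and V.~Zizler, \emph{Banach Space Theory}, Springer, New York, 2011.

\bibitem{Fed} H.~Federer, \emph{Curvature measures}, Trans. Amer. Math. Soc. \textbf{93} (1959), 418--491.

\bibitem{FM} J.~Fletcher and W.B.~Moors, \emph{Chebyshev sets}, J. Aust. Math. Soc. \textbf{98} (2015), 161--231.

\bibitem{HU} J.-B.~Hiriart-Urruty, \emph{Potpourri of conjectures and open questions in nonlinear analysis and optimization}, SIAM Rev. \textbf{49} (2007), 255--273.

\bibitem{Jia} M.~Jiang, \emph{On Johnson's example of a nonconvex Chebyshev set}, J. Approx. Theory \textbf{74} (1993), 152--158.

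\bibitem{Joh} G.G.~Johnson, \emph{A nonconvex set which has the unique nearest point property}, J. Approx. Theory \textbf{51} (1987), 289--332.

\bibitem{Kl1} V.~Klee, \emph{Convexity of Chebyshev sets}, Math. Ann. \textbf{142} (1961), 292--304.

\bibitem{Kl2} V.~Klee, \emph{Remarks on nearest points in normed linear spaces}, Proc. Colloquium on Convexity (Copenhagen, 1965), Copenhagen, 1967, 168--176.

\bibitem{Lie} A.~Lieutier, \emph{Any open bounded subset of $\R^n$ has the same homotopy type as its medial axis}, Comput.-Aided Des. \textbf{36} (2004), 1029--1046.

\bibitem{Ly} A.~Lytchak, \emph{A note on subsets of positive reach}, arXiv:2302.05157.

\bibitem{Mot} T.~Motzkin, \emph{Sur quelques propri\'et\'es caract\'eristiques des ensembles convexes}, Atti Accad. Naz. Lincei Rend. \textbf{21} (1935), 562--567.

\bibitem{PRT} R.A.~Poliquin, R.T.~Rockafellar, and L.~Thibault, \emph{Local differentiability of distance functions}, Trans. Amer. Math. Soc. \textbf{352} (2000), 5231--5249.

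\bibitem{RZ1} J.~Rataj and L.~Zaj\'{\i}\v{c}ek, \emph{On the structure of sets with positive reach}, arXiv:1604.08841.

\bibitem{RZ2} J.~Rataj and L.~Zaj\'{\i}\v{c}ek, \emph{A characterization of the local structure of two-dimensional sets with positive reach}, arXiv:2512.17606.

\bibitem{Vla} L.P.~Vlasov, \emph{Almost convex and Chebyshev sets}, Math. Notes \textbf{8} (1970), 776--779.

\bibitem{WF} U.~Westphal and J.~Frerking, \emph{On a property of metric projections onto closed subsets of Hilbert spaces}, Proc. Amer. Math. Soc. \textbf{105} (1989), 644--651.

\end{thebibliography}

\end{document}
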